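\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{const}[thm]{Construction}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\ep}{\varepsilon}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Einstein 5--manifolds with arbitrary torsion]
{Positive Einstein metrics on simply connected 5--manifolds
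with arbitrary torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact, simply connected 5--manifold with $W_3=0$
carries infinitely many Einstein metrics of positive scalar curvature
after connected sum with an explicit number of copies of $S^2\times S^3$.
In particular, for every finite Abelian group $A$, the group $A+A$ is the
torsion in the second homology of a simply connected positive Einstein
5--manifold. For Sasakian--Einstein manifolds only a short list of groups
occurs.
\end{abstract}

\maketitle

\tableofcontents

Most of the known Einstein 5--manifolds of positive scalar curvature are
Seifert bundles over complex orbifolds. Their second Betti number can be
anything, but their torsion is very special. Koll\'ar \cite{ko-es5} proved
that if $L$ is a compact, simply connected Sasakian--Einstein 5--manifold,
then the torsion subgroup of $H_2(L,\z)$ is one of
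$$
(\z/m)^2,\quad (\z/5)^4,\quad (\z/4)^4,\quad
(\z/3)^4,\quad (\z/3)^6,\quad (\z/3)^8,\quad (\z/2)^{2j}.
$$
Three structures are present on such a Seifert bundle: a circle action,
a complex structure on the base and an Einstein metric.
In \cite{ko-circ} he found the exact restrictions imposed by the first, and
showed that the second imposes further ones.

This paper is about the third. We prove that, for spin manifolds, the
Einstein equation by itself excludes no torsion group.

\begin{defn}
For a finite Abelian group $A$, let $\gamma(A)$ be the minimal number of its
generators. Let $L$ be a compact, simply connected 5--manifold. We need only
two values of the Barden invariant $i(L)$. It is $0$ if $L$ is spin. It is
$\infty$ if $w_2:H_2(L,\z)\to\z/2$ is nonzero but vanishes on the torsion.
Thus $i(L)\in\{0,\infty\}$ iff the integral Stiefel--Whitney class $W_3(L)$
is zero.
\end{defn}

\begin{thm}\label{main.thm}
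Let $L$ be a compact, simply connected 5--manifold with
$i(L)\in\{0,\infty\}$ and write $H_2(L,\z)=\z^k+A+A$ with $A$ finite.
Assume that $k$ is odd and $k\geq 2\gamma(A)+7$.

Then $L$ carries a sequence of Einstein metrics with $\ric(g)=\frac14g$
whose volumes tend to $0$.
\end{thm}

\begin{cor}
Let $L$ be a compact, simply connected 5--manifold with $W_3(L)=0$.
Then $L\#j(S^2\times S^3)$ carries infinitely many pairwise nonhomothetic
Einstein metrics of positive scalar curvature, for every large $j$ such that
$j+b_2(L)$ is odd.
\end{cor}

\begin{exmp}
For every $m$, the simply connected spin 5--manifold with
$H_2=\z^{11}+(\z/m)^4$ has positive Einstein metrics. For $m\geq6$ it has no
Sasakian--Einstein metric.
\end{exmp}

The theorem does not decide the cases where $k$ is small or even, or where
$W_3\neq0$. These restrictions come from the construction, and there is no
reason to think that they are necessary.

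\begin{say}[Earlier work]
The Sasakian examples are surveyed in \cite{bg}. Other positive Einstein
metrics are known on $SU(3)/SO(3)$, on $S^5$ and on the two $S^3$-bundles over
$S^2$; see \cite{besse, bohm, hsy}. To my knowledge, $SU(3)/SO(3)$ was the
only simply connected example whose torsion is not on the above list.

In dimension 4, Ozuch \cite{ozuch} recently found positive Einstein metrics
on infinitely many manifolds, including the connected sums of
$S^2\times S^2$; see also \cite{br-la, chu-st, li-sun}. These metrics are
toric. They bubble off, among other things, the periodic Schwarzschild metric
of Myers and Korotkin--Nicolai \cite{myers, kn}, whose use in gluing
constructions goes back to a proposal of Anderson \cite{and}.
Collapse to an interval with such a bubble at one end is suggested
in \cite{kerr}. We use this bubble at both ends.
The torsion comes from a chain of further bubbles, which lie along linked
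2--tori and have no common continuous symmetry.
The general pattern of gluing in a collapsing limit is that of
\cite{fos, hsvz}, and the balancing of the bubbles is analogous to the
doubling of minimal surfaces in \cite{ka-ya}.
\end{say}

The proof of (\ref{main.thm}) starts with an explicit Einstein metric on
$\T\times(0,\pi)$, where $\T$ is a 4--torus. Its two singular ends are closed
up by periodic Schwarzschild metrics. As $t$ moves through $(0,\pi)$, the flat
tori $\T\times\{t\}$ follow a diagonal flow on the space of lattices.
We choose an approximate orbit that enters the cusp $k-1$ times. Each time a
2--torus $\T_i\subset\T$ becomes very thin, and we replace a neighborhood of
it by a Schwarzschild metric times a circle. The intersection numbers of the
$\T_i$ produce the torsion.

The model metrics are recalled in Section 1. The topology is computed in
Section 2 and the orbit is chosen in Section 3. Sections 4--6 perturb the
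glued metric to an Einstein metric. The resulting manifold is identified by
the following.

\begin{thm}\cite{smale, barden}\label{smale.thm}
Two compact, simply connected 5--manifolds with the same $H_2$ and the same
Barden invariant are diffeomorphic. If the Barden invariant is $0$ or
$\infty$, then the torsion in $H_2$ has the form $A+A$.
\end{thm}

\begin{say}[Conventions]
The construction depends on a large integer $n$. Constants may depend on $L$
but not on $n$. We write $a\lesssim b$ for $a\leq Cb$, and $a\approx b$ for
$a\lesssim b\lesssim a$. We write $a\lessapprox b$, or $a=\tilde O(b)$, for
$|a|\leq C(\log n)^Cb$.
\end{say}

\section{Three model metrics}

\begin{say}[The neck]\label{neck.say}
Set
$$
(p_1,p_2,p_3,p_4)=\Bigl(\tfrac{1+\sqrt5}4,\ \tfrac12,\ 0,\
\tfrac{1-\sqrt5}4\Bigr)
\qtq{and} a(s)=\diag\bigl(e^{(p_i-1/4)s}\bigr).
$$
Then $\sum p_i=\sum p_i^2=1$ and $p_i+p_{5-i}=\frac12$.
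For $0<t<\pi$ put $s=\log\tan(t/2)$, so $\partial_s=\sin t\,\partial_t$.
On $\R^4\times(0,\pi)$ consider
$$
dt^2+(\sin t)^{1/2}\,|a(s)dx|^2.
\eqno{(\ref{neck.say}.1)}
$$
The second fundamental form $\kappa$ of the slices has eigenvalues
$\kappa_i=\frac14\cot t+(p_i-\frac14)/\sin t$ and trace $H=\cot t$. Since
$$
\partial_t\kappa_i+H\kappa_i=-\tfrac14\qtq{and}
\textstyle\sum\kappa_i^2=H^2+\tfrac34,
$$
the metric is Einstein with constant $\frac14$.
Let $\varrho$ be the linear map that reverses the order of the coordinates.
Then $\varrho a(s)\varrho=a(-s)$, so $(x,t)\mapsto(\varrho x,\pi-t)$ is an
isometry.
\end{say}

\begin{say}[Weyl metrics]\label{weyl.say}
The other two models are complete, Ricci flat 4--manifolds with an isometric
action of $S^1\times S^1$. Where the action is free, they have the form
$$
e^{2U_1}d\phi_1^2+e^{2U_2}d\phi_2^2+e^{2\nu}(d\rho^2+dz^2),
\qquad U_1+U_2=\log\rho.
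$$
View $(\rho,z)$ as cylindrical coordinates on $\R^3$. Such a metric is Ricci
flat iff $U_1$ is harmonic and
$$
\nu_\rho=-\tfrac1{2\rho}+\tfrac\rho2\textstyle\sum_i(U_{i,\rho}^2-U_{i,z}^2),
\qquad \nu_z=\rho\sum_iU_{i,\rho}U_{i,z}.
\eqno{(\ref{weyl.say}.1)}
$$
The axis $\rho=0$ is divided by {\it corners} into {\it rods} of type 1 and 2,
and $\partial_{\phi_i}$ vanishes over the rods of type $i$.
The function $U_1$ is the Newtonian potential of a uniform mass on the rods of
type 1. Thus $\rho\,\partial_\rho U_1$ is bounded, and $\partial_zU_1$ has
simple poles, with opposite coefficients, at the two ends of such a rod.
Near a corner, $e^{2\nu}$ is at most a constant times the inverse Euclidean
distance. Near an interior point of a rod of type $i$, the functions $\nu$ and
$U_i-\log\rho$ are smooth on $\R^3$, and their difference is constant along
the rod.
\end{say}

\begin{say}[The Schwarzschild metric]\label{schw.say}
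A single finite rod of type 1 gives $Z\cong\R^2\times S^2$ with the metric
$$
g_Z=\Bigl(\frac{1-m/2|y|}{1+m/2|y|}\Bigr)^2d\tau^2+
\Bigl(1+\frac m{2|y|}\Bigr)^4|dy|^2 .
$$
Here $y\in\R^3$, $|y|\geq m/2$ and $\tau$ has period $8\pi m$.
The functions $u_j=(1+m^2/4|y|^2)\,y_j$ are harmonic on $Z$, and
$\nabla^2u_j=O(m|y|^{-2})$.
\end{say}

\begin{say}[The periodic Schwarzschild metric]\label{per.say}
Take rods of type 1 of length $\lambda\in(0,1)$, centered at the integers.
By \cite{myers, kn} and \cite[Sec.4]{krwy} the periods of the $\phi_i$ can be
chosen so that the metric is smooth and complete. It is invariant under
$z\mapsto z+1$ and $z\mapsto-z$. Let $(Y,g_Y)$ be the quotient by
$z\mapsto z+1$.

Up to constants and errors $O(e^{-2\pi\rho})$, we have $U_1=\lambda\log\rho$
and $\nu=-\lambda(1-\lambda)\log\rho$. We fix $\lambda=(\sqrt5-1)/2$.
For suitable constant multiples $x_1,x_2,x_4$ of $\phi_1,\phi_2,z$, and for
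$R$ a constant multiple of $\rho^{1-\lambda(1-\lambda)}$, the product metric
on $Y\times\R$ is then
$$
g_Y+dx_3^2=dR^2+\textstyle\sum_{i=1}^4R^{2p_i}dx_i^2+O(e^{-R}),
\eqno{(\ref{per.say}.1)}
$$
with all derivatives. The volume growth of $Y$ is quadratic, so every bounded
subharmonic function on $Y$ is constant.

The space $Y$ retracts to the two spheres lying over the rods. These meet in
two points and have self intersection $0$. Hence $\pi_1(Y)=\z$ and $Y$ is spin.
\end{say}

\section{Surgeries along 2--tori}

Let $\Lambda\cong\z^4$ and $\T=(\Lambda\otimes\R)/\Lambda$.
A {\it plane} is a primitive sublattice $T\subset\Lambda$ of rank 2.
We also write $T$ for a generator of $\wedge^2T\subset\wedge^2\Lambda=H_2(\T,\z)$,
and $x\cdot y$ for the intersection form on $\wedge^2\Lambda$.

\begin{const}\label{top.const}
A {\it cap} is the compact manifold $W=\{R\leq n\}\times S^1\subset Y\times S^1$
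together with a linear identification $\partial W\cong\T$.
Let $e_1,e_2\in\Lambda$ be the classes of the $\phi_1$- and $\phi_2$-circles,
and let $\zeta:\Lambda\to\z$ be the class of $dz$.
The torus spanned by $\phi_1$ and $z$ retracts with degree $\pm1$ to the sphere
over the rod of type 2, and similarly with 1 and 2 exchanged. Thus
$$
\pi_1(W)=\Lambda/\langle e_1,e_2\rangle\qtq{and}
H_2(W,\z)=\wedge^2\Lambda/\wedge^2\ker\zeta.
$$
Attach caps with data $(e_1,e_2,\zeta)$ and $(e'_1,e'_2,\zeta')$ to the
left and right ends of $\T\times(\mbox{interval})$. Call the result $M_0$.

Next take planes $T_1,\dots,T_N$, primitive vectors $v_i\in T_i$ and heights
$t_1<\dots<t_N$. Let $\T_i\subset\T$ be the subtorus of $T_i$.
Remove a neighborhood $\T_i\times B^3$ of $\T_i\times\{t_i\}$, with its
translation invariant framing, and glue in $B^2\times S^1\times S^2$ so that
$v_i$ bounds $B^2$. Call the result $M$.
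We refer to $e_1,e_2,e'_1,e'_2,v_1,\dots,v_N$ as the {\it killed vectors}.

Define groups $G_j$ and maps $\Phi_j:\wedge^2\Lambda\to G_j$ as follows.
Let $\Phi_0$ be the projection to $G_0=\wedge^2\Lambda/\wedge^2\ker\zeta$, and
set
$$
G_j=G_{j-1}/\langle\Phi_{j-1}(T_j)\rangle+\z,\qquad
\Phi_j(x)=\bigl(\Phi_{j-1}(x),\ x\cdot T_j\bigr).
$$
Finally set $G=G_N/\Phi_N(\wedge^2\ker\zeta')$.
\end{const}

\begin{prop}\label{top.prop}
Assume that the killed vectors generate $\Lambda$. Then
\begin{enumerate}
\item $M$ is simply connected and $H_2(M,\z)\cong\z^N+G$,
\item $i(M)\in\{0,\infty\}$, and
\item $M$ is spin iff some homomorphism $\chi:\Lambda\to\z/2$ is $1$ on every
killed vector.
\end{enumerate}
\end{prop}

Proof. Let $M^\circ\subset\T\times(\mbox{interval})$ be the complement of the
$\T_i\times B^3$. Then $\pi_1(M^\circ)=\Lambda$, and $\pi_1(M)=1$ by van
Kampen's theorem.

The tori can be pushed to the boundary, so they meet no 3--cycle.
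Hence $H_2(M^\circ)$ is the direct sum of $\wedge^2\Lambda$, placed at the left
end, and of the free group on the meridian spheres $\sigma_1,\dots,\sigma_N$.
When a class $x\in\wedge^2\Lambda$ is moved past the height $t_i$, it changes
by $(x\cdot T_i)\sigma_i$, for a suitable orientation of $\sigma_i$.

For each attached piece, $H_2$ of its boundary maps onto $H_2$ of the piece.
The kernels are $\wedge^2\ker\zeta$, $\z T_i$ and $\wedge^2\ker\zeta'$.
The same holds for $H_1$, where the kernels are freely generated by the killed
vectors. So the Mayer--Vietoris sequence becomes
$$
0\to G\to H_2(M,\z)\to\z^{N+4}\to\Lambda\to0,
$$
which gives (1). The torsion lies in $G$, which is the image of
$H_2(M^\circ)$. Since $M^\circ$ is parallelizable, we get (2).

Spin structures on $M^\circ$ correspond to homomorphisms $\chi$, with $\chi=0$
for the translation invariant one. If a spin structure extends over an attached
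piece, then $\chi=1$ on the vectors killed in that piece. The converse follows
by counting. Indeed, each piece is spin, and its $H^1(\ ,\z/2)$ injects into
that of its boundary as the annihilator of the killed vectors. \qed

\begin{defn}\label{adm.defn}
Fix positive integers $q_1,\dots,q_J$ and set $N=2J$. Fix a basis
$f_1,\dots,f_4$ of $\Lambda$ with $\ker\zeta=\langle f_1,f_2,f_3\rangle$.
Put
$$
T^0_{2j-1}=f_1\wedge(f_2+q_jf_4)\qtq{and} T^0_{2j}=f_2\wedge f_3.
$$
A {\it twist} along a plane $T$ is an automorphism of $\Lambda$ that is the
identity on $T$, on $\Lambda/T$ and on $\Lambda/2\Lambda$.
A sequence of planes is {\it admissible} if
$$
T_1=T_1^0\qtq{and} T_{i+1}=\theta_i\cdots\theta_1T^0_{i+1},
$$
where $\theta_i$ is a twist along $T_i$.
Note that $T_i\cdot T_{i+1}=T^0_i\cdot T^0_{i+1}\neq0$.
\end{defn}

The geometry forces us to use very large twists. Fortunately, they do not
affect the homology.

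\begin{prop}\label{G.prop}
Assume that $T_1,\dots,T_N$ is admissible and $\zeta'(T_N)=\z$. Then
$$
G\cong\z+\textstyle\sum_j(\z/q_j)^2.
$$
\end{prop}

Proof. Let $\theta$ be a twist along $T_i$. It acts trivially on the graded
pieces of the filtration $\z T_i\subset T_i^\perp\subset\wedge^2\Lambda$.
Hence there is a $y\in T_i^\perp$ such that
$\theta x\equiv x+(x\cdot T_i)y$ modulo $T_i$ for all $x$.
Consider the automorphism of $G_i$ that fixes the first summand and adds
$\Phi_i(y)$ to the generator of the second. It carries $\Phi_i$ to
$\Phi_i\circ\theta$. By induction, $(G_N,\Phi_N\circ\theta_{N-1}\cdots\theta_1)$
is isomorphic to the corresponding pair for the planes $T_i^0$.
So we may assume that $T_i=T_i^0$.

Write $x=\sum_{a<b}x_{ab}f_a\wedge f_b$. We claim that
$G_{2j}=\z^3+\sum_{l\leq j}(\z/q_l)^2$, with $\Phi_{2j}(x)=(x_{14},x_{24},x_{34})$
lying in the summand $\z^3$. This holds for $j=0$. Assume it for $j-1$, put
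$q=q_j$, and omit the torsion that has already split off.
The plane $T_{2j-1}$ maps to $(q,0,0)$, so
$$
\Phi_{2j-1}(x)=(x_{14}\bmod q,\ x_{24},\ x_{34},\ x_{34}+qx_{23})\in\z/q+\z^3.
$$
Next $T_{2j}$ maps to $(0,0,0,q)$, so
$$
\Phi_{2j}(x)=(x_{14}\bmod q,\ x_{24},\ x_{34},\ x_{34}\bmod q,\ x_{14})
\in\z/q+\z^2+\z/q+\z.
$$
The image is a complement to $(\z/q)^2$, which proves the claim.

Finally $\zeta(T_N)=0$ and $\zeta'(T_N)=\z$, so $\zeta,\zeta'$ are part of a
basis of the dual of $\Lambda$. Hence
$\wedge^2\Lambda/(\wedge^2\ker\zeta+\wedge^2\ker\zeta')\cong\z$. \qed

\section{A path of lattices}

Let $L$ be as in (\ref{main.thm}). Set $N=2J=k-1$. Since $J\geq\gamma(A)+3$,
we can write
$$
A=\textstyle\sum_{j=1}^J\z/q_j\qtq{with} q_1=q_2=q_3=1.
$$

\begin{say}[The lattice of a cap]\label{cap.say}
Let $E_1,\dots,E_4$ be the standard basis of $\R^4$, and write
$\R^2_+=\langle E_1,E_2\rangle$ and $\R^2_-=\langle E_3,E_4\rangle$.
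For $i=1,2,4$ let $e_i\in\R E_i$ be the period of $x_i$ in (\ref{per.say}.1).
Set
$$
e_3=n^{-1}e_1+n^{-2}e_2+n^{-3}E_3\qtq{and}
\Lambda=\langle e_1,e_2,e_3,e_4\rangle\subset\R^4.
$$
The part $R\leq n$ of $(Y\times\R)/\z e_3$ is a cap, and
$\ker\zeta=\langle e_1,e_2,e_3\rangle$ is $O(1/n)$-dense in
$\langle E_1,E_2,E_3\rangle$. In (\ref{adm.defn}) we use the basis
$$
f_1=n^2e_3-ne_1-e_2,\quad f_2=e_3,\quad f_3=e_1,\quad f_4=e_4-e_3.
$$
Then $T_1=\Lambda\cap\R^2_-$ and $\zeta(T_1)=\z$. Define $\chi:\Lambda\to\z/2$
by $\chi(e_i)=1$ for all $i$. Since $\chi(f_1)=\chi(f_3)=1$, it is nonzero on
every member of an admissible sequence.

Let $V\approx n^{-3}$ be the covolume of $\Lambda$, and let
$x_0:\Lambda\to\R^4$ be $V^{-1/4}$ times the inclusion.
\end{say}

\begin{defn}\label{path.defn}
A {\it path} is a family of embeddings $x(S):\Lambda\to\R^4$ of covolume 1 such
that $x(S+S')=a(S')x(S)$, except at a bounded number of {\it jumps}.
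At a jump, $x$ is multiplied on the left by a matrix $1+O(n^{-2})$.

A path defined for $0\leq S\leq2\Theta$ gives flat metrics on $\T$.
Set $\ep=2e^{-\Theta}$ and $S=s+\Theta$, with $s=\log\tan(t/2)$ as before.
The length of $v\in\Lambda\otimes\R$ at time $t$ is
$$
|v|=(\ep^3V\sin t)^{1/4}\,|x(S)v|_{\R^4}.
\eqno{(\ref{path.defn}.1)}
$$
Between the jumps, adding $dt^2$ gives a metric locally isometric to
(\ref{neck.say}.1). The area of $\T_i$ is denoted by $|\T_i|$.
A family of flat tori has {\it bounded shape} if the ratio of diameter to
injectivity radius is bounded.
\end{defn}

\begin{lem}\label{mix.lem}
For every $C$ there is a $C'$ with the following property.
Let $\Gamma,\Gamma'\subset\R^2$ be lattices of covolume 1 with no nonzero
vector shorter than $n^{-C}$, each with a nonzero homomorphism to $\z/2$.
If $S\geq C'\log n$, there are $g,g'\in SL_2(\R)$ of the form $1+O(n^{-2})$
such that $g'\diag(e^S,e^{-S})g$ carries $\Gamma$ to $\Gamma'$ and respects the
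homomorphisms.
\end{lem}

Proof. These pairs form the quotient of $SL_2(\R)$ by a subgroup of index 3 in
$SL_2(\z)$. The diagonal flow on it is exponentially mixing
\cite{ratner}, \cite[Sec.2.4]{kl-ma}. That is, for smooth compactly supported
functions,
$$
\textstyle\int F_1\bigl(\diag(e^S,e^{-S})\,\cdot\bigr)F_2=\int F_1\int F_2+
O\bigl(e^{-cS}\|F_1\|\,\|F_2\|\bigr),
$$
with $c>0$ and a fixed Sobolev norm. Apply this to bump functions of radius
$n^{-2C-3}$ at $\Gamma'$ and $\Gamma$. Their integrals and norms are bounded
above and below by powers of $n$, so the left side is positive once $C'$ is
large. \qed

\begin{prop}\label{path.prop}
For $n$ large there are a path with $\Theta\approx\log n$, an admissible
sequence $T_1,\dots,T_N$, primitive vectors $v_i\in T_i$ and intervals
$I_1<\dots<I_N$ in $[2\log n,2\Theta-2\log n]$ with the following properties.
\begin{enumerate}
\item $x(S)=a(S)x_0$ for $S\leq2\log n$. After a suitable identification of
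$\Lambda$ with a second copy of itself, $x(2\Theta-S)=\varrho\,a(S)x_0$ for
$S\leq2\log n$.
\item Let $e'_1,e'_2,\zeta'$ come from this second copy. Then the manifold $M$
of (\ref{top.const}) is diffeomorphic to $L$.
\item The $I_i$ have bounded length, and they are at distance at least 2 from
the jumps and from each other.
\item For $S\in I_i$, the tori $\T_i$ and $\T/\T_i$ have bounded shape. Let
$\delta$ and $\ell$ be their diameters, and set $r=\sin t$, $m=|v_i|/8\pi$. Then
$$
\ell\leq r/n,\qquad nm\approx\ell^2/r,\qquad \delta\leq m/n.
$$
\item $\partial_s\log(|v_i|\,|\T_i|)$ is at most $-\frac12$ at the left end of
$I_i$ and at least $\frac12$ at the right end.
\end{enumerate}
\end{prop}

Proof. With respect to $\R^2_+\oplus\R^2_-$ we have
$$
a(S)=\begin{pmatrix}e^{\alpha S}b(S)&0\\0&e^{-\alpha S}b(S)\end{pmatrix},
\qtq{and we set}
u(S)=\begin{pmatrix}1&e^{2\alpha S}\\0&1\end{pmatrix}.
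$$
Here $\alpha=p_1/2$ lies in $(\frac14,\frac34)$, and $b(S)$ is a nontrivial
diagonal flow in $SL_2(\R)$. Note that $a(S')u(S)=u(S+S')a(S')$.
The plane $\Pi=u(0)\R^2_-=\{(y,y)\}$ is invariant under $\varrho$.

We build the path in stages. At the beginning of stage $i$ the time is
$O(\log n)$ and $x(T_i)\subset\R^2_-$. Stage 1 begins at $S=2\log n$.
In what follows, $n^{O(1)}$ denotes a factor lying between two powers of $n$
whose exponents depend only on the earlier stages.

\medskip
{\it Step 1. Making $\T_i$ thin.} Let $i<N$. Choose $S_i=C_i\log n$ with $C_i$
large; $\Theta$ will be chosen larger still.
Apply (\ref{mix.lem}) to the rescalings of $x(T_i)\subset\R^2_-$ and of the
projection of $x(\Lambda)$ to $\R^2_+$. After a block diagonal jump at the
beginning of the stage, both have bounded shape at time $S_i$.
Now replace $x(S)$ by $u(S-S_i)x(S)$ throughout the stage. This costs another
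jump at the beginning, and at time $S_i$ we have $x(T_i)\subset\Pi$.

Within bounded distance from $S_i$, the tori $\T_i$ and $\T/\T_i$ have bounded
shape, and (\ref{path.defn}.1) gives
$$
r=n^{O(1)}\ep e^{S_i},\qquad
\delta=n^{O(1)}\ep e^{(1/4-\alpha)S_i},\qquad
\ell=n^{O(1)}\ep e^{(1/4+\alpha)S_i}.
$$
Hence
$$
\ell/r=n^{O(1)}e^{(\alpha-3/4)S_i}\qtq{and}
\delta r/\ell^2=n^{O(1)}e^{(3/4-3\alpha)S_i}.
\eqno{(\ref{path.prop}.6)}
$$
Both exponents are negative. By the choice of $C_i$, these ratios, and
their product $\delta/\ell$, are smaller than any prescribed power of $n$.

\medskip
{\it Step 2. The choice of $v_i$.} We require that $|v_i|\approx\ell^2/nr$
and that $x(S_i)v_i=(y,y)$ with $\frac12\leq y_1/y_2\leq2$. This gives (4).
The derivative in (5) equals
$$
\tfrac34\cos t+\partial_S\log\bigl(|a(S-S_i)(y,y)|\cdot
|\wedge^2a(S-S_i)\Pi|\bigr).
$$
As $S-S_i\to\pm\infty$, the second term tends to $\pm(p_1-\frac14+2\alpha)$,
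uniformly in $y$. This number exceeds $\frac54$. So (5) holds for an interval
$I_i$ of fixed length centered at $S_i$. The stage ends 2 units after $I_i$.

There are also arithmetic requirements. Set
$Q_i=\Lambda/\langle e_1,e_2,v_1,\dots,v_i\rangle$. Let $F$ be $\q$, or
$\z/p$ for a prime $p$ dividing the order of the torsion of $Q_{i-1}$.
We ask that $v_i$ be nonzero in $Q_{i-1}\otimes F$ whenever the image of $T_i$
is nonzero. We also ask that $\chi(v_i)=1$, except that $\chi(v_6)=0$ if
$i(L)=\infty$. These are compatible at $p=2$, since the vectors with $\chi=1$
span $T_i/2T_i$ and since $Q_5=0$ by Step 5.

So it is enough that $v_i$ avoid one line and lie in a given primitive residue
class modulo some $q=n^{O(1)}$. Put $K=\ell^2/nr\delta$.
By M\"obius inversion, the allowed sector contains at least
$c(K/q)^2-O(K\log K)$ primitive vectors of this class. For $C_i$ large,
such a $v_i$ therefore exists.

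\medskip
{\it Step 3. The next plane.} Consider the end of stage $i$.
The real 2--planes transverse to $x(T_i)$ form an affine space, and
$\R^2_-$ is uniformly transverse to $x(T_i)$. The twists along $T_i$ act on this
space as a lattice of translations with covering radius $O(\delta/\ell)$.
Since $T^0_i\cdot T^0_{i+1}\neq0$, we can choose $\theta_i$ so that
$x(T_{i+1})$ is within $O(n^{-2})$ of $\R^2_-$. A jump moves it into $\R^2_-$,
and stage $i+1$ begins.

\medskip
{\it Step 4. Closing up.} Let $\Theta=C_N\log n$ with $C_N$ large. Run stage $N$
forward. On a second copy $\Lambda'$ of $\Lambda$, run stage 1 and reflect it
by $x(S)\mapsto\varrho\,x(2\Theta-S)$. Denote the reflected path by $x'$, and
its plane and character by $T'$ and $\chi'$.

Before multiplying by $u$, the covolumes of $x(T_N)$ and $x'(T')$ are
$n^{O(1)}e^{-2\alpha S}$ and $n^{O(1)}e^{-2\alpha(2\Theta-S)}$.
They agree at a time $S_N=\Theta+O(\log n)$, where the implied constant does not
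depend on $C_N$. Use this time for Step 1 on both sides. Then both planes lie in
$\Pi$ at time $S_N$, and (\ref{path.prop}.6) still holds.

On the reflected side use both jumps of (\ref{mix.lem}). We can thus arrange
that at time $S_N$ we have $x(T_N)=x'(T')$, that $\chi$ and $\chi'$ agree on this
lattice, and that $x(\Lambda)$ and $x'(\Lambda')$ have the same image in
$\R^4/\Pi$. The isomorphisms $\Lambda'\cong\Lambda$ inducing these
identifications form a principal homogeneous space under
$\operatorname{Hom}(\Lambda/T_N,T_N)$. Since $\chi|_{T_N}\neq0$, one of them
matches $\chi'$ with $\chi$. After changing it by a twist, $x$ and $x'$ differ by
a unipotent matrix $1+O(\delta/\ell)$. So we can pass from $x$ to $x'$ by a jump.

Choose $v_N$ and $I_N$ as in Step 2, and postpone the jumps at $S_N$ until
2 units after $I_N$. This changes their size by a bounded factor.
We now have (1) and (3--5).

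\medskip
{\it Step 5. The topology.} The plane $T_1$ injects into $Q_0=\z^2$, so $Q_1$
has rank 1. Since $q_2=1$, we have $T_2+T_3=\Lambda$. Hence $v_2$ or $v_3$
lowers the rank, and for each $p$ with $\dim Q_1/pQ_1=2$ one of them lowers this
dimension. Thus $Q_3$ is finite cyclic. In the same way $T_4+T_5=\Lambda$ gives
$Q_5=0$.

By (\ref{top.prop}) and (\ref{G.prop}), $M$ is simply connected with
$H_2(M,\z)=\z^{N+1}+A+A$. The only homomorphism that can satisfy
(\ref{top.prop}.3) is $\chi$, so $i(M)=i(L)$ by the choice of $v_6$.
Now (2) follows from (\ref{smale.thm}). \qed

\section{Infinitesimal deformations of the models}

\begin{say}\label{ops.say}
For a symmetric 2--tensor $h$ and a 1--form $\beta$ set
$$
Bh=-\dv h+\tfrac12d\tr h,\qquad P\beta=\nabla^*\nabla\beta-\ric(\beta),\qquad
\cL h=\Delta_Lh-\tfrac12h,
$$
where $\Delta_L$ is the Lichnerowicz Laplacian. Let $D\beta$ be the symmetrized
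covariant derivative, so $2DX$ is the Lie derivative of $g$ along $X$.
On functions, $\Delta=\tr\nabla^2$.

The linearization of the Ricci tensor is $\ric'=\frac12\Delta_L-DB$, and
$B\ric=0$, $2BD=P$; see \cite[Ch.1]{besse}. If $\ric=\frac14g$ then $B\cL=PB$.
If $\ric=0$ then $B\Delta_L=PB$ and $\Delta_L\nabla^2=-\nabla^2\Delta$.

Let $\iota$ be the involution $x\mapsto-x$ of the neck and of $Y\times\R$.
A tensor is called {\it even} if it is $\iota$-invariant. On $Z\times\R$, with
coordinate $w$ on $\R$, we use
$\iota(\tau,w,y)=(-\tau,-w,-y_1,-y_2,y_3)$.
\end{say}

\begin{say}[Invariant tensors on the neck]\label{ode.say}
Let $h$ be even and translation invariant on (\ref{neck.say}.1). In the obvious
orthonormal frame, with index $0$ for $dt$, we have $h_{0i}=0$.
Write $\bh=(h_0,\dots,h_4)$ for the diagonal entries and put
$Q=\sum_{i\geq1}\kappa_i(h_i-h_0)$. The sectional curvatures are
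$-\kappa_i\kappa_j$ and $\frac14+H\kappa_i-\kappa_i^2$, and we obtain
$$
\begin{array}{rcl}
(\cL h)_{ij}&=&-\Delta h_{ij}+(\kappa_i-\kappa_j)^2h_{ij}\qquad(i\neq j),\\[.5ex]
(\cL h)_i&=&-\Delta h_i+2\kappa_iQ-\frac12h_0,\\[.5ex]
(\cL h)_0&=&-\Delta h_0-2HQ+\frac32h_0-\frac12\sum_{i\geq1}h_i,\\[.5ex]
\dv h&=&(\partial_th_0-Q)\,dt,\\[.5ex]
P(f\,dt)&=&\bigl(-\Delta f+(H^2+\frac12)f\bigr)dt.
\end{array}
$$
Here $\sin^2t\cdot\Delta=\partial_s^2$. Let a prime denote $\partial_s$.
The equations $\cL h=0$ and $P(f\,dt)=0$ become
$$
h_{ij}''=(p_i-p_j)^2h_{ij},\qquad \bh''={\mathcal A}(s)\bh,\qquad
f''=(\cos^2t+\tfrac12\sin^2t)f.
\eqno{(\ref{ode.say}.1)}
$$
As $s\to\pm\infty$ we have ${\mathcal A}(s)=2\xi_\pm\xi_\pm^T+O(e^{-2|s|})$, where
$\xi_-=(-1,p_1,\dots,p_4)$ and $\xi_+=(-1,p_4,\dots,p_1)$.
Moreover ${\mathcal A}(s)$ is symmetric and, for every $s$, it vanishes on the
2--dimensional space
$$
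\fb=\bigl\{\bh:\ h_0=0,\ \textstyle\sum h_i=\sum p_ih_i=0\bigr\}.
$$
The lines $\fb_-=\fb\cap(h_3=0)$ and $\fb_+=\fb\cap(h_2=0)$ are distinct.
\end{say}

\begin{lem}\label{neck.lem}
A bounded, even, translation invariant solution of $\cL h=0$ on the neck is a
constant element of $\fb$. A solution of $P\beta=0$ with these properties is zero.
\end{lem}

Proof. The first and last equations in (\ref{ode.say}.1) have no nonzero bounded
solution. This settles $\beta$ and the $h_{ij}$.

Since $\bh$ is bounded, $\bh'$ and $\xi_\pm\cdot\bh$ are $O(|s|e^{-2|s|})$ as
$s\to\pm\infty$. So $Bh$ is bounded, and $PBh=0$ gives $Bh=0$.
The trace of $h$ is a bounded solution of
$(\partial_t^2+\cot t\,\partial_t+\frac12)\tr h=0$. It vanishes because
$\frac12$ is not an eigenvalue of the unit 2--sphere.

Thus $Q=\partial_th_0$, and $(\cL h)_0=0$ reads
$(\partial_t^2+3\cot t\,\partial_t)h_0=2h_0$. The left side is the Laplacian of
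the unit 4--sphere, so $h_0=0$. Then $Q=0$ and $h_i''=0$. Hence $\bh$ is
constant and lies in $\fb$. \qed

\medskip
The next lemma is a linearized form of the usual reduction to Weyl coordinates;
compare \cite[App.B]{li-sun}.

\begin{lem}\label{weyl.lem}
Let $h$ be a bounded, $S^1\times S^1$-invariant tensor on $Y$ or on $Z$ with
$\Delta_Lh=0$. On $Z$ assume also that $h\to0$ at infinity.
Then $h=cg+DX$ for a constant $c$ and a smooth invariant vector field $X$ with
$\nabla^*\nabla X=0$.
\end{lem}

Proof. By elliptic estimates on local covers, $\nabla h$ decays like the inverse
distance. Since $\nabla^*\nabla Bh=0$, the maximum principle gives $Bh=0$.
Thus $\ric'(h)=0$, and $X$ is automatically harmonic once it is found.

It is enough to find $X$ where the action is free. Indeed, the equation
$DX=h-cg$ expresses $\nabla^2X$ linearly in terms of $\nabla h$ and $\Rm*X$.
So $(X,\nabla X)$ satisfies a linear differential equation with smooth
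coefficients along every curve. It therefore extends across a set of
codimension 2 as a Lipschitz, and then as a smooth, solution.

The reflections $\phi_i\mapsto-\phi_i$ are isometries. They split $h$ into parts
of three kinds, each of which solves $\ric'=0$.

\medskip
{\it Case 1: $h$ is a multiple of $d\phi_1d\phi_2$.} Its orthonormal component
satisfies
$$
\Delta_{\R^3}h_{12}=|\nabla(U_1-U_2)|^2h_{12}.
$$
So $h_{12}^2$ is bounded and subharmonic off the axis, hence also across it.
On $\R^2\times S^1$ it must be constant, and then zero by the equation.
On $\R^3$ it is zero since it decays.

\medskip
{\it Case 2: $h=e^{2U_i}d\phi_i\cdot\sigma$, with $\sigma$ a 1--form in
$(\rho,z)$.} The equation says that $\rho e^{2U_i}{*d\sigma}$ is constant, where
$*$ is the Hodge star of the orbit space. Since
$|e^{U_i}{*d\sigma}|\lesssim|\nabla h|+|h||\nabla U_i|$, this constant is seen to
be zero at a rod of type $i$. So $\sigma$ is closed. On $Y$ its period is at most
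$\int|h|e^{\nu-U_i}dz$, up to a constant factor, and this tends to $0$ as
$\rho\to\infty$. Thus $\sigma=df$, and $X$ is a multiple of $f\partial_{\phi_i}$.

\medskip
{\it Case 3: $h$ is invariant under both reflections.} Let a dot denote the
variation in the direction $h$. The $\dot U_i$ are bounded, and the variation of
$\rho=e^{U_1+U_2}$ is $\dot\rho=\rho(\dot U_1+\dot U_2)$.
The Ricci flat equations say in particular that $\rho$ is harmonic on the orbit
space. So the variation $\sigma$ of $*d\rho=dz$ is closed.
Its Euclidean norm is $O(|h|+\rho e^\nu|\nabla h|)$, hence bounded.
For $h=g$ we get $\sigma=dz$. Thus, after subtracting a multiple of $g$ in the
case of $Y$, we can write $\sigma=d\dot z$. Set
$$
X=\dot\rho\,\partial_\rho+\dot z\,\partial_z\qtq{and} h^*=h-2DX.
$$
The variation $h^*$ fixes $\rho$ and $*d\rho$, hence the conformal structure of
the orbit space. So it is a variation through metrics of the form
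(\ref{weyl.say}), and
$$
h^*=2U^*\bigl(e^{2U_1}d\phi_1^2-e^{2U_2}d\phi_2^2\bigr)+
2\nu^*e^{2\nu}(d\rho^2+dz^2),
$$
where $U^*=\dot U_1-X(U_1)$ is harmonic off the axis. It is bounded at infinity
and near the interior points of the rods. At the two corners it grows at most
like the inverse distance. So it is harmonic apart from two simple poles.

We now remove the poles. Adding a constant to $\dot z$ changes $U^*$ by a
multiple of $\partial_zU_1$. On $Y$ this is enough, since boundedness at infinity
forces the coefficients of the poles to be opposite. On $Z$ we may still subtract
a multiple of $g$. This changes $U^*$ by a multiple of
$(\rho\partial_\rho+z\partial_z)U_1-\frac12$, whose polar part is independent of
that of $\partial_zU_1$.

So $U^*$ is constant, and then $\nu^*$ is constant by (\ref{weyl.say}.1).
Approach an interior point of a rod of type $i$, and compare the orthonormal
$\rho\rho$- and $\phi_i\phi_i$-components. For $h$ their difference tends to $0$
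by continuity and rotational symmetry. For $DX$ the difference is
$$
\partial_\rho\dot\rho-\dot\rho/\rho+X(\nu-U_i+\log\rho),
$$
which also tends to $0$. The two types of rods give $\nu^*=U^*$ and
$\nu^*=-U^*$. Hence $h^*=0$. \qed

\begin{lem}\label{cap.lem}
Consider bounded, even solutions of $\Delta_Lh=0$ on $Y\times\R$ that are
invariant under translations of $x_1,x_2,x_3$. Each is within $O(R^{-2})$ of a
constant diagonal tensor $\bh_\infty$. The map $h\mapsto\bh_\infty$ is an
isomorphism onto the orthogonal complement of $\R\xi_-+\fb_-$ in $\R^5$.

A solution of $P\beta=0$ with the same properties is zero.
\end{lem}

Proof. The equation $\Delta u=1$ on $Y$ reads $\Delta_{\R^3}u=e^{2\nu}$.
Solving it on $\R^2\times S^1$ by Fourier series in $z$, we get an even invariant
solution $u=R^2/4+c\log R+O(e^{-R})$. It is bounded near the axis, hence smooth on
$Y$. The tensors $g_Y+dx_3^2$, $dx_3^2$ and $2\nabla^2u$ are solutions, with limits
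$$
(1,1,1,1,1),\qquad(0,0,0,1,0),\qquad(1,p_1,\dots,p_4).
$$
These form a basis of the stated complement. We show that there are no other
solutions.

A bounded solution of $\nabla^*\nabla=0$ on $Y$ has subharmonic norm, so it is
parallel. A nonflat Ricci flat 4--manifold has no parallel 1--form, and $dx_3$ is
not even. This proves the claim about $\beta$. It also shows that, up to a
multiple of $dx_3^2$, the tensor $h$ lives on $Y$.

By (\ref{weyl.lem}), $h=cg_Y+DX$, and we may take $X$ even. The trace of $h$ is
bounded and harmonic, so $\dv X$ is constant. Subtracting a multiple of
$\nabla u$, we may assume that $\dv X=0$.
Since $|\nabla^2X|\lesssim R^{-1}+R^{-2}|X|$, the field $X$ grows at most
polynomially.

For large $R$ let $\bar X$ be the average of $X$ over $x_4$. It is radial because
$X$ is even. It is exponentially small because $X$ has no flux. The difference
$X-\bar X$ is harmonic up to an exponentially small error, and the $x_4$-circles
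have length $O(R^{p_4})$. So the gradient estimate bounds $|X-\bar X|$ at $R$ by
$O(R^{p_4-1})$ times its supremum over $[R/2,2R]$, plus an exponentially small
term. Iterating this, we see that $X\to0$ at infinity. Hence $X=0$. \qed

\begin{lem}\label{schw.lem}
Let $h=O(|y|^{-1/2})$ be an even solution of $\Delta_Lh=0$ on $Z\times\R$ that
is invariant under translations of $\tau$ and $w$. Then $h$ is a multiple of
$\nabla^2u_3$.
\end{lem}

Proof. The components involving $dw$ vanish by the maximum principle.
Without the parity condition, the solutions form a representation of $SO(3)$.
Every irreducible representation of $SO(3)$ has a nonzero vector fixed by the
rotations about the $y_3$-axis. We show that every solution fixed by these is a
multiple of $\nabla^2u_3$. The representation is then spanned by the
$\nabla^2u_j$, and its even elements are the multiples of $\nabla^2u_3$.

By (\ref{weyl.lem}), $h=cg_Z+DX$. From
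$|\nabla^2X|\lesssim|y|^{-3/2}+|y|^{-3}|X|$ we see that $X=O(|y|)$ and that
$\nabla X$ is within $O(|y|^{-1/2})$ of a constant matrix.
By $\tau$-invariance $\nabla_{\partial_\tau}X\to0$, so the $\tau\tau$-component
gives $c=0$. The constant matrix is then skew, kills $\partial_\tau$ and commutes
with the rotations about the axis. Subtracting a Killing field, we may assume that
$X=O(|y|^{1/2})$.

The Cartesian components of $X$ now have Euclidean Laplacian $O(|y|^{-5/2})$, so
they converge at infinity. The limit is a combination of $\partial_\tau$ and
$\partial_{y_3}$. By the maximum principle, $X$ is the corresponding combination
of $\partial_\tau$ and $\nabla u_3$. \qed

\section{Linear estimates}

\begin{say}[The metric on $M_0$]\label{g0.say}
Take the path of (\ref{path.prop}), smooth each jump over an interval of length 1
in $S$, and add $dt^2$ to (\ref{path.defn}.1). For $S\leq\frac32\log n$ and
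$t=\ep R$ this metric is
$$
\ep^2\bigl(dR^2+\textstyle\sum(1+O(t^2))R^{2p_i}dx_i^2\bigr).
$$
Use a cutoff on $n\leq R\leq2n$ to join it to the metric $\ep^2(g_Y+dx_3^2)$ on the
cap. Do the same at the other end. This defines an $\iota$-invariant metric $g_0$
on $M_0$, with operators $\cL_0,P_0,B_0$. From now on all tensors are even.

Set $r=\sin t$ on the neck and $r=\ep\max(1,R)$ on the caps. Then
$|\nabla^j\Rm|\lesssim r^{-2-j}$. Let $|f|_j$ denote, at each point, the
$C^{j,1/2}$ norm of $f$ on a ball of radius $cr$, with each derivative weighted by
$r$. The ball is pulled back by the exponential map, so Schauder estimates hold
uniformly in spite of the collapsing. We have
$$
r^2\,|\ric(g_0)-\tfrac14g_0|_0\lesssim n^{-2},
$$
and the left side vanishes near the intervals $I_i$.

The flow $a(S)$ stretches by at most $e^{(p_1-1/4)S}$. Starting from the nearer
end, we get
$$
\operatorname{diam}(\T\times\{t\})\lesssim r\,e^{-(1-p_1)(\Theta-|s|)}.
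\eqno{(\ref{g0.say}.1)}
$$
\end{say}

\begin{prop}\label{basic.prop}
For $n$ large,
$$
\sup|h|\leq\Theta^3\sup r^2|\cL_0h|_0\qtq{and}
\sup|\beta|\leq\Theta^3\sup r^2|P_0\beta|_0.
$$
In particular, $\cL_0$ and $P_0$ are invertible on even tensors.
\end{prop}

Proof. Assume that along a sequence $n\to\infty$ we have $\sup|h|=1$ and
$r^2|\cL_0h|_0\leq\Theta^{-3}$. Then $|h|_2$ is bounded. After passing to a
subsequence, $h$ converges on compact subsets of three spaces: the two copies of
$Y\times\R$, and the neck (\ref{neck.say}.1). On $Y\times\R$ the limit is
invariant under translations of $x_1,x_2,x_3$, since $\ker\zeta$ becomes dense.
On the neck it is translation invariant by (\ref{g0.say}.1).
By (\ref{neck.lem}) the limit on the neck is a constant ${\mathbf b}\in\fb$.

It remains to compare the three limits across the long regions between them.
Set $E(s)=e^{-|s|/10}+e^{-(\Theta-|s|)/10}$. Let $\bar h$ be the average of $h$
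over $\T$, with diagonal part $\bh$. By (\ref{g0.say}.1), $h-\bar h=O(E)$.
The average solves (\ref{ode.say}.1) up to an error
$O(\Theta^{-3}+e^{-(\Theta-|s|)})$.

Consider either half $\pm s\geq0$. By the maximum principle, the $\bar h_{ij}$ and
$\xi_\pm\cdot\bh$ are $O(E+\Theta^{-3})$. The projection $\bh^\circ$ of $\bh$ to
$\xi_\pm^\perp$ has second derivative $O(E+\Theta^{-3})$. Hence
$$
\bh^\circ(s)=\bh^\circ(\pm\Theta/2)+(s\mp\Theta/2)\,{\mathbf v}_\pm+
O(E+\Theta^{-1}),
\eqno{(\ref{basic.prop}.1)}
$$
where ${\mathbf v}_\pm$ is the derivative of $\bh^\circ$ at $\pm\Theta/2$.

We claim that ${\mathbf v}_\pm=O(\Theta^{-2})$. Let $\eta$ be one of the solutions
in (\ref{cap.lem}), with limit $\eta_\infty$. Apply Green's formula to $h$ and
$\eta$ on the left cap $R\leq n$, and divide by $\ep^3V$. The interior term is
$O(\Theta^{-3}\log n)$. The boundary term is $\eta_\infty\cdot\bh'+O(n^{-2})$.
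Between $R=n$ and $s=-\Theta/2$, the derivative of $\bh^\circ$ changes by
$O(\Theta^{-2})$. Thus $\eta_\infty\cdot{\mathbf v}_-=O(\Theta^{-2})$, which means
that ${\mathbf v}_-$ is within $O(\Theta^{-2})$ of the line $\fb_-$.
In the same way ${\mathbf v}_+$ is within $O(\Theta^{-2})$ of $\fb_+$.

On the other hand, ${\mathcal A}(s)$ vanishes on $\fb$. So the projection of $\bh$
to $\fb$ has second derivative $O(\Theta^{-3})$ on all of $|s|\leq\Theta/2$, and
the projections of ${\mathbf v}_-$ and ${\mathbf v}_+$ to $\fb$ differ by
$O(\Theta^{-2})$. Since $\fb_-\neq\fb_+$, the claim follows.

Now (\ref{basic.prop}.1) shows that $h={\mathbf b}+O(E)+o(1)$ on both halves.
Thus the limits on the two copies of $Y\times\R$ tend to ${\mathbf b}$ at infinity.
By (\ref{cap.lem}), ${\mathbf b}$ is orthogonal to $\fb_-$ and to $\fb_+$.
So ${\mathbf b}=0$ and all three limits vanish. Then $\sup|h|\to0$, a
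contradiction.

For $\beta$ the argument is shorter. The three limits vanish by (\ref{neck.lem})
and (\ref{cap.lem}), and the last equation of (\ref{ode.say}.1) gives
$\beta=O(E)+o(1)$. Both operators are self adjoint, so injectivity implies
invertibility. \qed

\begin{say}[Weights]\label{weights.say}
Choose heights $t_i$ whose $S$-coordinates lie in $I_i$. All estimates below are
uniform in this choice. When working near one $t_i$, we drop the index $i$ and use
the notation of (\ref{path.prop}.4).

Let $\Sigma$ be the slab $|t-t_i|\leq\frac1{10}\sin t_i$. Let $\hat g$ be the flat
product metric on $\T\times\R$ obtained by freezing the coefficients of $g_0$ at
$t_i$. On $\Sigma$ let $d$ be the larger of $m$ and the $\hat g$-distance to
$\T_i\times\{t_i\}$, and set
$$
\mu=\frac md+\frac d{nr},\qquad \bar\mu=\frac md+\frac1n,\qquad
\omega=\min(1,n\mu),\qquad\bar\omega=1.
$$
Outside the slabs set $d=r$, $\mu=\bar\mu=1/n$ and $\omega=\bar\omega=1$.
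From now on $|f|_j$ is defined with $d$ in place of $r$.
For $\varpi\in\{\mu,\omega\}$ put
$$
\|f\|_{\varpi,0}=\sup\frac{d^2|f|_0}{\varpi}\qtq{and}
\|h\|_{\varpi,2}=\sup\frac{|h|}{\bar\varpi}+\sup\frac{d\,|\nabla h|_1}{\varpi}.
$$
Note that $\mu\lesssim\omega\leq n\mu$ and $\omega\bar\varpi\lesssim\varpi$.
Since $nm\approx\ell^2/r$, we also have
$$
\int_\Sigma\mu d^{-2}\lessapprox m|\T_i|\qtq{and}
\operatorname{vol}(\partial\Sigma)\approx nmr|\T_i|.
\eqno{(\ref{weights.say}.1)}
$$
\end{say}

\begin{prop}\label{outer.prop}
On $M_0$ we have $\|h\|_{\varpi,2}\lessapprox\|\cL_0h\|_{\varpi,0}$ for
$\varpi\in\{\mu,\omega\}$. The same holds for $P_0$.
\end{prop}

Proof. We solve $\cL_0h=f$ with this bound, assuming that $\|f\|_{\varpi,0}=1$.
If $f$ is supported where $d\geq r(\log n)^{-C}$, it is enough to use
(\ref{basic.prop}) and Schauder estimates at scale $r$.

So let $f$ be supported in the inner half of a slab. Using the heat operator of
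$\hat g$ on each component, set
$$
u=\int_0^{r^2}e^{\sigma\hat\Delta}f\,d\sigma,\qtq{so that}
-\hat\Delta u=f-e^{r^2\hat\Delta}f.
$$
The heat kernel at time $R^2$, and $R$ times its gradient, are bounded by a
Gaussian of width $O(R)$ divided by the volume of a ball of radius $R$
\cite{li-yau}. For $R\geq\delta$ this volume is $\approx|\T_i|R\min(R,\ell)^2$.

Put $m_*=m$ if $\varpi=\mu$ and $m_*=nm$ if $\varpi=\omega$. Consider the mean of
$|f|$ over the ball of radius $R$ about a given point. It is $O(\varpi/d^2)$ for
$R\leq d/2$, and for larger $R$ it is
$$
\tilde O\Bigl(\frac{\min(R,m_*)}{R\min(R,\ell)^2}\Bigr).
$$
Integrate these bounds over $0\leq R\leq r$, against $R\,dR$ for $u$ and against
$dR$ for its gradient. This gives $|u|\lessapprox\bar\varpi$ and
$d|\nabla u|\lessapprox\varpi$. Schauder estimates, applied on each ball to $u$
minus its value at the center, then give $\|u\|_{\varpi,2}\lessapprox1$.

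Cut off $u$ near $\partial\Sigma$. The coefficients of $\cL_0+\hat\Delta$ of
orders 2, 1, 0 are $O(d/r)$, $O(1/r)$, $O(1/r^2)$. Hence
$$
d^2|\cL_0u-f|_0\lessapprox(d/r)\,\varpi.
$$
Split this remainder by a cutoff at $d\approx r(\log n)^{-C}$. For $C$ large, the
inner part has norm at most $\frac12$. The outer part is covered by the first
case. Iterating gives the solution. The proof for $P_0$ is the same. \qed

\begin{say}[The metric on $M$]\label{glue.say}
By (\ref{path.prop}.4), $nm\lesssim\ell/n$. So the tube $d\leq3nm$ is embedded.
In it we can write $\hat g=d\tau^2+dw^2+|dy|^2$. Here $(\tau,w)$ are coordinates
along $\T_i$, the $\tau$-axis points along $v_i$, and $y_3=t-t_i$.

Since $|v_i|=8\pi m$, the group $T_i/\z v_i\cong\z$ acts freely on $Z\times\R$.
Its quotient fills in the tube as required in (\ref{top.const}).
Set $g_S=g_Z+dw^2$. Then
$$
g_S=\hat g+\eta+O(m^2/d^2),\qtq{where}
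\eta=\frac{2m}{|y|}\bigl(|dy|^2-d\tau^2\bigr).
$$
With respect to $\hat g$, the tensor $\eta$ is harmonic and $B\eta=0$.

Fix a cutoff function $\psi\geq0$ that is 1 on $[0,1]$ and 0 on $[2,\infty)$.
Define $\tilde g$ on $M$ to be $g_0$ outside the tubes, and in each tube
$$
\tilde g=\hat g+\bigl(1-\psi(d/10m)\bigr)(g_0-\hat g)+\psi(d/nm)(g_S-\hat g).
$$
This metric is smooth and $\iota$-invariant, and $d^2|\Rm|\lesssim\omega$.
Below, $\cL,P,B$ without subscripts refer to $\tilde g$.

The interaction of $g_0-\hat g=O(d/r)$ with $g_S-\hat g=O(m/d)$ contributes
$O(m/rd^2)$ to the Ricci tensor, and $m/r\lesssim n^{-3}$. Hence
$$
\ric(\tilde g)-\tfrac14\tilde g=\cE_1+\cE_2,\qquad
\|\cE_1\|_{\omega,0}\lesssim1/n,\qquad\|\cE_2\|_{\mu,0}\lesssim1/n.
\eqno{(\ref{glue.say}.1)}
$$
Here $\cE_1=\ric'_{\hat g}\bigl(\psi(d/nm)\eta\bigr)$ on the shells
$nm\leq d\leq2nm$, and $\cE_1=0$ elsewhere.

For a tensor $h$ on $M$, let $h^\flat$ be $h$ multiplied by $1-\psi(d/20m)$ in each
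tube, viewed as a tensor on $M_0$. Since $\tilde g-g_0=O(m/d)$ on its support,
$$
\|\cL_0h^\flat-(\cL h)^\flat\|_{\mu,0}\lesssim\|h\|_{\omega,2},
\eqno{(\ref{glue.say}.2)}
$$
and similarly for $P$. Finally, on the $i$th bubble set
$k_i=m^{-1}\psi(d/5m)\nabla^2u_3$. Then $k_i^\flat=0$ and
$\|k_i\|_{\mu,0}\approx1$.
\end{say}

\begin{prop}\label{lin.prop}
For $n$ large the following hold on $M$.
\begin{enumerate}
\item For every $f$ there are a unique $h$ and unique constants $c_i$ such that
$\cL h=f+\sum c_ik_i$ and $\int\langle h,k_i\rangle=0$ for all $i$. They satisfy
$$
\|h\|_{\omega,2}+\textstyle\sum|c_i|\lessapprox\|f\|_{\omega,0}.
$$
\item $\|\beta\|_{\mu,2}\lessapprox\|P\beta\|_{\mu,0}$.
\end{enumerate}
\end{prop}

Proof. The problem in (1) has index 0, so we only need the estimate.
By (\ref{outer.prop}) and (\ref{glue.say}.2), $h^\flat=h_1+h_2$ with
$\|h_1\|_{\omega,2}\lessapprox\|f\|_{\omega,0}$ and
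$\|h_2\|_{\mu,2}\lessapprox\|h\|_{\omega,2}$.
Outside the tubes $d\leq m\sqrt n$, both $\mu/\omega$ and $\bar\mu$ are
$O(n^{-1/2})$. So the $\omega$-norm of $h$ on that region is
$$
\tilde O\bigl(\|f\|_{\omega,0}+n^{-1/2}\|h\|_{\omega,2}\bigr).
\eqno{(\ref{lin.prop}.3)}
$$

On $\Omega=\{d\leq2m\sqrt n\}$ we have $\omega=1$ and $\tilde g=g_S+O(1/n)$.
We claim that, with $\Delta_L$ taken for $g_S$,
$$
|c|+\sup_\Omega|h|\lesssim\sup_{\partial\Omega}|h|+
\log n\cdot\sup_\Omega d^2|\Delta_Lh-ck|_0.
\eqno{(\ref{lin.prop}.4)}
$$
Otherwise, rescale so that $m=1$, and take a sequence for which the left side is 1
and the right side tends to 0. For $d$ larger than a constant,
$$
\Delta|h|\geq-Cd^{-3}-o(1/\log n)\,d^{-2}.
$$
There $\Delta d^{-1/2}\leq-\frac18d^{-5/2}$ and $\Delta\log d\geq\frac12d^{-2}$.
Using $d^{-1/2}$ and $\log(2\sqrt n/d)$ as barriers, we get
$|h|\leq Cd^{-1/2}+o(1)$.

So a subsequence converges on $Z\times\R$ to a pair $(h,c)\neq(0,0)$ with
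$\Delta_Lh=ck$ and $h=O(d^{-1/2})$. Since $\delta/m\to0$, the limit is invariant
under translations of $\tau$ and $w$. Pairing the equation with $\nabla^2u_3$ over
$Z$ gives $c=0$. By (\ref{schw.lem}), $h$ is a multiple of $\nabla^2u_3$, and it is
orthogonal to $k$. Hence $h=0$. This contradiction proves (\ref{lin.prop}.4).

Now (\ref{lin.prop}.3--4) and Schauder estimates bound
$\|h\|_{\omega,2}+\sum|c_i|$ by (\ref{lin.prop}.3). The term with $n^{-1/2}$ can be
absorbed, which gives (1).

The same argument applies to $P$, without the $k_i$, since a decaying solution of
$\nabla^*\nabla\beta=0$ is zero. Thus
$\|\beta\|_{\omega,2}\lessapprox\|P\beta\|_{\omega,0}\lesssim\|P\beta\|_{\mu,0}$.
Then (\ref{outer.prop}) and (\ref{glue.say}.2) give
$\|\beta^\flat\|_{\mu,2}\lessapprox\|P\beta\|_{\mu,0}$.
Where $d\lesssim m$ the two norms are equivalent, so (2) follows. \qed

\section{Construction of the Einstein metrics}

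\begin{say}[Solving modulo the $k_i$]\label{solve.say}
For $g=\tilde g+h$ set $\beta=Bh$ and consider the equation
$$
\ric(g)-\tfrac14g+D_g\beta=\textstyle\sum c_ik_i,\qquad\int\langle h,k_i\rangle=0.
\eqno{(\ref{solve.say}.1)}
$$
The left side is $\cE_1+\cE_2+\frac12\cL h+{\mathcal Q}(h)$. The terms of
${\mathcal Q}$ have the form $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with
coefficients depending smoothly on $h$. So, for small $h$ and $h'$,
$$
\|{\mathcal Q}(h)-{\mathcal Q}(h')\|_{\omega,0}\lesssim
\bigl(\|h\|_{\omega,2}+\|h'\|_{\omega,2}\bigr)\|h-h'\|_{\omega,2}.
$$
By (\ref{lin.prop}.1) and the contraction principle, (\ref{solve.say}.1) has a
unique solution of norm at most $n^{-1/2}$, and
$$
\|h\|_{\omega,2}+\textstyle\sum|c_i|\lessapprox1/n.
\eqno{(\ref{solve.say}.2)}
$$
The solution is smooth by elliptic regularity. For fixed $n$, the manifolds
$(M,\tilde g)$ form a smooth family over the box of parameters $(t_1,\dots,t_N)$.
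By uniqueness, the $c_i$ are continuous functions on this box.

Applying $2B_g$ to (\ref{solve.say}.1) gives
$$
P_g\beta=2\textstyle\sum c_iB_gk_i.
\eqno{(\ref{solve.say}.3)}
$$
Since $\omega\bar\varpi\lesssim\varpi$, the operator $P_g-P$ has norm
$\tilde O(1/n)$ for both weights. So (\ref{lin.prop}.2) holds for $P_g$ as well.
In particular, if all the $c_i$ vanish then $\beta=0$ and $g$ is Einstein.
\end{say}

It remains to compute the $c_i$. They are much smaller than the bound
(\ref{solve.say}.2), so we extract them by evaluating the flux of $\beta$ out of a
slab in two ways.

\begin{prop}\label{bal.prop}
There is a constant $C_0>0$ such that, at $t=t_i$,
$$
\bigl(C_0+\tilde O(1/n)\bigr)c_i=
-\frac{8\pi m}r\Bigl(\partial_s\log\bigl(|v_i|\,|\T_i|\bigr)+\tilde O(1/n)\Bigr).
$$
\end{prop}

Proof. On $\Sigma$ the metric $g_0$ is Einstein. Let $X=f(t)dt$ be the solution of
$P_0X=0$ with $f(t_i)=1$ and $\partial_tf(t_i)=0$. Then
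$|\nabla^jX|\lesssim r^{-j}$. Using $g_0$ and the outer normal ${\mathbf n}$, set
$$
F=\int_{\partial\Sigma}\bigl(\langle\beta,\nabla_{\mathbf n}X\rangle-
\langle\nabla_{\mathbf n}\beta,X\rangle\bigr).
$$
We call a term {\it negligible} if it is $\tilde O(m|\T_i|/nr)$.

\medskip
{\it First evaluation, on $M_0$.} Near $\partial\Sigma$ we have
$\beta=B_0h^\flat$. Green's formula and $P_0B_0=B_0\cL_0$ give
$$
F=\int_\Sigma\langle B_0\cL_0h^\flat,X\rangle.
$$
We have $\|{\mathcal Q}(h)\|_{\mu,0}\leq n\|{\mathcal Q}(h)\|_{\omega,0}
\lessapprox1/n$. So (\ref{glue.say}.1--2) and (\ref{solve.say}.1--2) imply that
$$
\|\cL_0h^\flat+2\cE_1\|_{\mu,0}\lessapprox1/n.
$$
Integrate by parts once more. By (\ref{weights.say}.1), up to negligible terms,
$$
F=-2\int_\Sigma\bigl\langle\cE_1,\ \nabla X-\tfrac12(\dv X)g_0\bigr\rangle.
$$
Here $\int|\cE_1|\lesssim m|\T_i|$, and $d/r\lesssim n^{-2}$ on the support of
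$\cE_1$. So we may replace $g_0$ by $\hat g$, and the second factor by its value
$\kappa-\frac12H\hat g$ at $t_i$.

Recall that $\cE_1=(-\frac12\hat\Delta-DB)(\psi\eta)$ on the shell. The form
$B(\psi\eta)$ is supported in the shell, so the $DB$ term integrates to zero.
The divergence theorem gives
$$
-2\int\cE_1=8\pi m|\T_i|\bigl(|dy|^2-d\tau^2\bigr).
$$
Finally,
$$
\bigl\langle|dy|^2-d\tau^2,\ \kappa-\tfrac12H\hat g\bigr\rangle=
-(2\kappa_{\tau\tau}+\kappa_{ww})=-\partial_t\log\bigl(|v_i|\,|\T_i|\bigr).
$$
Thus, up to negligible terms,
$$
F=-8\pi m|\T_i|\,r^{-1}\partial_s\log\bigl(|v_i|\,|\T_i|\bigr).
\eqno{(\ref{bal.prop}.1)}
$$

\medskip
{\it Second evaluation, on $M$.} Cut off $\beta$ between $\Sigma$ and the slab of
twice the width. In that region $|\beta|_1\lessapprox1/nr$ by
(\ref{solve.say}.2). So (\ref{solve.say}.3) and the estimate for $P_g$ give
$$
|\beta|\lessapprox\bigl(|c_i|/m+1/r\bigr)\bar\mu\qtq{on}\Sigma.
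$$
Let $\tilde X=\psi(d/nm)\,du_3+(1-\psi(d/nm))X$. The form $du_3$ is harmonic for
$g_S$, and on the shell it differs from $X$ by $O(1/n)$. Hence
$\|P_g\tilde X\|_{\omega,0}\lessapprox1/n$ on $\Sigma$.
From $\omega\bar\mu\lesssim\mu$ and (\ref{weights.say}.1) we get
$$
\int_\Sigma|\beta|\,|P_g\tilde X|\lessapprox\bigl(|c_i|+m/r\bigr)|\T_i|/n.
$$
Since $u_3$ is harmonic, integration by parts gives
$$
2\int\langle B_gk_i,\tilde X\rangle=
2\int\langle k_i,\nabla^2u_3\rangle_{g_S}+\tilde O(|\T_i|/n)=
\bigl(C_0+\tilde O(1/n)\bigr)|\T_i|.
$$
By scaling, $C_0>0$ depends only on $\psi$.

Now apply Green's formula for $P_g$ to $\beta$ and $\tilde X$, and use
(\ref{solve.say}.3). The boundary term differs from $F$ by
$\tilde O(n^{-2}r^{-2})\operatorname{vol}(\partial\Sigma)$, which is negligible.
So, up to negligible terms, $F=(C_0+\tilde O(1/n))\,c_i|\T_i|$.
Comparing this with (\ref{bal.prop}.1) completes the proof. \qed

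\begin{say}[Proof of (\ref{main.thm})]
Let $n$ be large. By (\ref{bal.prop}) and (\ref{path.prop}.5), $c_i$ is positive
when $t_i$ is at the left end of its interval and negative at the right end,
whatever the other $t_j$ are. By the Poincar\'e--Miranda form of Brouwer's theorem,
the $c_i$ have a common zero in the box. There (\ref{solve.say}) gives a metric
with $\ric(g)=\frac14g$ on $M$, and $M$ is diffeomorphic to $L$ by
(\ref{path.prop}.2). By (\ref{solve.say}.2) its volume is $O(\ep^3V)$, which tends
to $0$ as $n\to\infty$. \qed
\end{say}

\end{document}
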